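\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Differentiability in a Compact Null Set]{Upcrossings and Differentiability of Lipschitz Functions in a Compact Null Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Preiss and Speight that, for $n>1$, some Lebesgue null subset of $\R^n$ meets the set of differentiability points of every Lipschitz map $\R^n\to\R^{n-1}$. Our null set is compact and is defined by counting zeros in binary expansions. The point of differentiability is chosen at random, and Doob's upcrossing argument takes the place of the variational principle.
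\end{abstract}

\maketitle

\section{Introduction}

By Rademacher's theorem, the points at which a Lipschitz map $f\colon\R^n\to\R^m$ fails to be differentiable form a Lebesgue null set. Whether every null set is contained in a set of this kind depends on $m$ and $n$. For $m=n=1$ the answer is yes, and Zahorski \cite{Zah46} characterized the sets that occur. Positive answers for $m\geq n$ were announced by Alberti, Cs\"ornyei and Preiss \cite{ACP10} when $n=2$, and by Cs\"ornyei and Jones in general (see the introduction of \cite{AM16}). Preiss \cite{Pre90} found that the answer is no for $n>m=1$, and Preiss and Speight \cite{PS15} proved that it is no whenever $n>m$. It is enough to treat $m=n-1$. We give a new proof of their theorem, which also shows that the null set may be taken compact.

\begin{theorem}\label{main}
For each $n>1$ there is a compact set $N\subset\R^n$ of Lebesgue measure zero such that every Lipschitz map $f\colon\R^n\to\R^{n-1}$ is differentiable at some point of $N$.
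\end{theorem}

The only earlier proof known to us that covers all $n$ is the one in \cite{PS15}, which produces a dense $G_\delta$ set. It adapts a method of Lindenstrauss, Preiss and Ti\v{s}er \cite{LPT12}. A variational principle is applied on a complete metric space of points and directions of regular differentiability, and four kinds of perturbation are then estimated to show that $f$ is differentiable at the minimizer. We use no variational principle, regular differentiability, porosity or maximal inequality. Apart from Rademacher's theorem and elementary probability and analysis, we need only the Lebesgue--Besicovitch differentiation theorem.

For real valued functions, and so for $n=2$ in Theorem \ref{main}, a compact null set was first constructed by Dor\'e and Maleva \cite{DM11}. Such sets can even have Hausdorff or Minkowski dimension one \cite{DM12,DyM16}. We know of no earlier compact example in Theorem \ref{main} for $n\geq3$. Our set is not small in the sense of dimension; see Remark \ref{finalremark}.

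Here is the idea of the proof. We choose a random point $X$ by descending through nested cubes $Q_1\supset Q_2\supset\cdots$. Each step is biased by a plane wave, whose frequency vector $\nu$ we are free to select. Whatever we select, the bias puts $X$ in a fixed compact null set with positive probability. Moreover, $f$ is almost surely differentiable at $X$ provided the averages $L_j$ of $f'$ over $Q_j$ converge almost surely.

Without the bias, $(L_j)$ would be a bounded martingale and so would converge. The bias creates a drift, but by the divergence theorem the drift of $\langle H,L_j\rangle$ is negligible for every matrix $H$ with $H\nu=0$. Now Doob's proof of martingale convergence needs much less than the martingale property. It needs only that one particular gambler, who wins $\langle H_j,L_{j+1}-L_j\rangle$ at step $j$, has bounded expected winnings. The stake $H_j$ is known before the step is taken, and it has $n$ columns but only $n-1$ rows. So we can select $\nu$ in its kernel.

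Several ingredients come from earlier work. From \cite{PS15} we take the idea of using singular measures that are uniform along hyperplanes and leave no large holes. Controlling averages of derivatives along hyperplanes by the divergence theorem is also central to \cite{PS15} and to the mean value estimates of \cite{LPT12}; compare the $\varepsilon$-differentiability theorem of De Pauw and Huovinen \cite{dPH02}. Our measures are variants of Riesz products \cite[Chapter V]{Zyg59}. The upcrossing argument is Doob's \cite{Doo53}. Merging countably many betting strategies into one is standard in game-theoretic probability \cite{SV01}, and upcrossing strategies are applied to differentiability on the line in \cite{BMN16,FKNS14}. Finally, Mal\'y and Zelen\'y \cite{MZ06} discovered that a bounded sequence in the plane can be forced to converge by constraining one linear functional of each increment, and Deville and Matheron \cite{DeM07} extended this to higher dimensions. Section \ref{choice} can be read as a stochastic version of their game. No result of these works is assumed.

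Section \ref{measures} constructs the random point. Section \ref{criterion} shows that convergence of averages implies differentiability, and Section \ref{nullset} defines $N$. The frequencies are chosen in Section \ref{choice}, and the drift is estimated in Section \ref{estimate}.

Throughout, $n>1$ is fixed. We write $|A|$ for the Lebesgue measure of a set $A$, $B(x,s)$ for a closed Euclidean ball, $\fint$ for an average, and $|\nu|_1=\sum_i|\nu_i|$. Matrices have $n-1$ rows and $n$ columns, and carry the Hilbert--Schmidt inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$.

\section{Steered Measures}\label{measures}

For $j\geq1$ let $r_j=2^{-j(j-1)}$, and let $\cQ_j$ be the family of closed dyadic cubes of side $r_j$ in $[0,1]^n$. The \emph{children} of $Q\in\cQ_j$ are the cubes of $\cQ_{j+1}$ contained in $Q$, and $Q$ is their \emph{parent}. At step $j$ we use waves of period $2^{-j^2}$, which is much smaller than a parent and much larger than a child:
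\begin{equation}\label{scales}
2^{j^2}r_j=2^j,\qquad 2^{j^2}r_{j+1}=2^{-j},\qquad r_{j+1}=4^{-j}r_j.
\end{equation}

Split the positive integers into consecutive blocks $J_1,J_2,\ldots$, where $J_k$ has $8^{nk}$ elements, and write $k(j)=k$ for $j\in J_k$. Then $k(j)$ is nondecreasing, tends to infinity, and satisfies $k(j)\leq j$.

\begin{definition}\label{steering}
A \emph{steering} assigns to each $Q\in\cQ_j$, $j\geq1$, a nonzero vector $\nu_Q\in\Z^n$ with $|\nu_Q|_1\leq k(j)$. Given a steering, a cube $Q\in\cQ_j$ and a child $R$ of $Q$, put
\[w_Q(x)=1+\tfrac12\cos\bigl(2\pi 2^{j^2}\langle\nu_Q,x\rangle\bigr),\qquad p(Q,R)=\frac1{|Q|}\int_R w_Q(x)\dd x.\]
\end{definition}

Since $2^{j^2}r_j\nu_Q$ is a nonzero integer vector, the cosine has mean zero on $Q$. Hence $\sum_Rp(Q,R)=1$. Also
\begin{equation}\label{comparable}
\frac12\,\frac{|R|}{|Q|}\leq p(Q,R)\leq\frac32\,\frac{|R|}{|Q|}.
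\end{equation}
A steering therefore determines a Markov chain of cubes $Q_j\in\cQ_j$, which starts at $Q_1=[0,1]^n$ and passes from $Q$ to its child $R$ with probability $p(Q,R)$. Note that $Q_j$ determines $Q_1,\ldots,Q_{j-1}$. We denote by $X$ the unique point of $\bigcap_jQ_j$ and by $\mu$ its distribution.

\begin{lemma}\label{interior}
For every steering the following statements hold.
\begin{enumerate}
\item Almost surely, $B(X,r_{j+1})\subset Q_j$ for all sufficiently large $j$.
\item If $Q\in\cQ_j$ then $\mu(\partial Q)=0$ and $\mu(Q)=\PP(Q_j=Q)$.
\item If $R,R'\in\cQ_{j+3}$ lie in the same cube of $\cQ_j$ then $\mu(R')\leq27\mu(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The proportion of children of $Q\in\cQ_j$ that touch $\partial Q$ is at most $2n4^{-j}$. By \eqref{comparable}, $Q_{j+1}$ touches $\partial Q_j$ with probability at most $3n4^{-j}$. When it does not, $B(X,r_{j+1})\subset Q_j$. So (1) follows from the Borel--Cantelli lemma. Since the cubes are nested, $X$ is then almost surely interior to every $Q_j$, which gives (2). For (3), use (2) and apply \eqref{comparable} three times.
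\end{proof}

\section{A Criterion for Differentiability}\label{criterion}

We use the Lebesgue--Besicovitch theorem in the following form \cite[Section 1.7.1]{EG92}.

\begin{theorem}\label{besicovitch}
Let $\mu$ be a finite Borel measure on $\R^n$ and let $h$ be a $\mu$-integrable function with values in a Euclidean space. Then for $\mu$ almost every $x$,
\[\lim_{s\to0}\fint_{B(x,s)}\|h-h(x)\|\dd\mu=0.\]
\end{theorem}

Given a Lipschitz map $f\colon\R^n\to\R^{n-1}$ and a cube $Q$, we write
\[L(Q)=\fint_Qf'(y)\dd y.\]
This is an average with respect to Lebesgue measure, so it does not depend on any steering.

\begin{proposition}\label{differentiable}
Let $f\colon\R^n\to\R^{n-1}$ be Lipschitz. If a steering is such that $L(Q_j)$ converges almost surely, then $f$ is almost surely differentiable at $X$.
\end{proposition}

\begin{proof}
Let $g_j$ equal $L(Q)$ on the interior of each $Q\in\cQ_j$, and zero elsewhere. These functions are uniformly bounded and converge $\mu$ almost everywhere to a function $g$. Put $\omega_i=\sup_{j\geq i}\|g_j-g\|$. For $\mu$ almost every $x$,
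\begin{itemize}
\item $\omega_i(x)\to0$ as $i\to\infty$;
\item the conclusion of Theorem \ref{besicovitch} holds at $x$ for $g$ and for every $\omega_i$;
\item for all large $j$, the ball $B(x,r_{j+1})$ lies in a cube of $\cQ_j$.
\end{itemize}
Fix such a point $x$ and let $M=g(x)$. We show that $f$ has derivative $M$ at $x$.

For small $s>0$ define $j=j(s)$ by $r_{j+2}<3s\leq r_{j+1}$, and put $h_s=g_{j+3}$ and $\rho=r_{j+3}$. As $s\to0$ we have $j\to\infty$ and $\rho/s\to0$. For each $i$ and all small $s$ we have $\|h_s-M\|\leq\omega_i+\|g-M\|$, and the $\mu$-average of the right side over $B(x,2s)$ tends to $\omega_i(x)$. Since $i$ is arbitrary,
\begin{equation}\label{muaverage}
\lim_{s\to0}\fint_{B(x,2s)}\|h_s-M\|\dd\mu=0.
\end{equation}

We transfer this to Lebesgue measure. Let $s$ be so small that $\sqrt n\rho\leq s$ and $B(x,3s)$ lies in a cube of $\cQ_j$. The cubes $R\in\cQ_{j+3}$ that meet $B(x,2s)$ lie in $B(x,3s)$, so there are at most $(6s/\rho)^n$ of them. By Lemma \ref{interior}(3), each of them satisfies
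\[\mu(B(x,2s))\leq27(6s/\rho)^n\mu(R).\]
Those that meet $B(x,s)$ lie in $B(x,2s)$. Summing over the latter cubes gives
\begin{equation}\label{lebesgueaverage}
\begin{split}
\frac1{s^n}\int_{B(x,s)}\|h_s(y)-M\|\dd y&\leq\sum_R(\rho/s)^n\|L(R)-M\|\\
&\leq27\cdot6^n\fint_{B(x,2s)}\|h_s-M\|\dd\mu.
\end{split}
\end{equation}

Now let $f_s(z)=(f(x+sz)-f(x))/s$. If $\varphi$ is a smooth function with compact support in the open unit ball, then
\[\begin{split}
\int\varphi(z)(f_s'(z)-M)\dd z&=\int\varphi(z)(f'-h_s)(x+sz)\dd z\\
&\qquad+\int\varphi(z)(h_s(x+sz)-M)\dd z.
\end{split}\]
The second term on the right tends to zero by \eqref{muaverage} and \eqref{lebesgueaverage}. In the first term, the bounded function $z\mapsto(f'-h_s)(x+sz)$ has mean zero on each cube $(R-x)/s$, $R\in\cQ_{j+3}$, and $\varphi$ oscillates by at most $\Lip(\varphi)\sqrt n\rho/s$ on such a cube. So this term is $O(\rho/s)$ and also tends to zero.

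Consequently, any uniform limit of the maps $f_s$ on $B(0,1)$ along a sequence $s\to0$ has distributional derivative $M$. It vanishes at the origin, so it is the map $z\mapsto Mz$. Since $f_s(0)=0$ and $\Lip(f_s)\leq\Lip(f)$, the Arzel\`a--Ascoli theorem shows that $f_s(z)\to Mz$ uniformly on $B(0,1)$ as $s\to0$. That is, $f'(x)=M$.
\end{proof}

\section{The Compact Null Set}\label{nullset}

All the waves allowed at step $j$ have a crest at each point of the lattice $2^{-j^2}\Z^n$. So every steering brings $X$ close to these lattices unusually often. For $j\in J_k$ let
\[A_j=\bigcup_z2^{-j^2}\bigl(z+[0,2^{-k}]^n\bigr),\qquad z\in\{0,1,\ldots,2^{j^2}-1\}^n.\]
Thus $x\in A_j$ when each coordinate of $x$ has a binary expansion with zeros in the places $j^2+1,\ldots,j^2+k$. By \eqref{scales} and the inequality $k\leq j$, the set $A_j$ is a union of cubes of $\cQ_{j+1}$, and
\begin{equation}\label{proportion}
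|A_j\cap Q|=2^{-nk}|Q|\quad\text{for every }Q\in\cQ_j.
\end{equation}

\begin{definition}\label{defN}
Let $S_k=8^{-nk}\sum_{j\in J_k}1_{A_j}$ and
\[N=\bigl\{x\in[0,1]^n: S_k(x)\geq\tfrac98\,2^{-nk}\text{ for every }k\geq5\bigr\}.\]
\end{definition}

\begin{proposition}\label{size}
The set $N$ is compact and Lebesgue null. For every steering, $\PP(X\in N)\geq11/12$.
\end{proposition}

\begin{proof}
The sets $A_j$ are closed, so each $S_k$ is upper semicontinuous and $N$ is compact.

By \eqref{proportion}, the sets $A_j$ are independent with respect to Lebesgue measure on $[0,1]^n$. So $S_k$ has mean $2^{-nk}$ and variance at most $8^{-nk}$. For every $k\geq5$, Chebyshev's inequality gives
\[|N|\leq\frac{8^{-nk}}{(2^{-nk}/8)^2}=64\cdot2^{-nk}.\]
Hence $|N|=0$.

Now fix a steering, and let $k\geq5$, $j\in J_k$ and $Q\in\cQ_j$. If $x\in A_j$ then $2^{j^2}\langle\nu_Q,x\rangle$ is within $k2^{-k}\leq1/6$ of an integer, so $w_Q(x)\geq5/4$. Let $Y_j$ be the indicator of the event $Q_{j+1}\subset A_j$. Then $Y_j\leq1_{A_j}(X)$ and, by \eqref{proportion},
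\[\EE(Y_j\mid Q_j)\geq\tfrac54\,2^{-nk}.\]
The variables $Y_j-\EE(Y_j\mid Q_j)$ are martingale differences, hence orthogonal, and they are bounded by one. So their average $Z_k$ over $j\in J_k$ satisfies $\EE Z_k^2\leq8^{-nk}$. Since $S_k(X)\geq Z_k+\frac54\,2^{-nk}$, Chebyshev's inequality gives
\[\PP(X\notin N)\leq\sum_{k\geq5}\PP\bigl(Z_k<-2^{-nk}/8\bigr)\leq\sum_{k\geq5}64\cdot2^{-nk}\leq\frac1{12}.\qedhere\]
\end{proof}

\section{Choice of the Steering}\label{choice}

What remains is to adapt the steering to a given function.

\begin{proposition}\label{convergence}
For every Lipschitz map $f\colon\R^n\to\R^{n-1}$ there is a steering for which $L(Q_j)$ converges almost surely.
\end{proposition}

\begin{claim}
Proposition \ref{convergence} implies Theorem \ref{main}.
\end{claim}

\begin{proof}
The set $N$ of Definition \ref{defN} is compact and null, and depends only on $n$. Given $f$, use the steering from Proposition \ref{convergence}. By Propositions \ref{differentiable} and \ref{size}, with probability at least $11/12$ the point $X$ lies in $N$ and $f$ is differentiable at $X$.
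\end{proof}

From here on we fix $f$, and assume as we may that $\Lip(f)\leq1$. All entries of the matrices $L(Q)$ then lie in $[-1,1]$. The following bound on the drift is proved in Section \ref{estimate}.

\begin{lemma}\label{drift}
There is a constant $C$, depending only on $n$, with the following property. For any steering, any $Q\in\cQ_j$ and any matrix $H$ with $\|H\|\leq1$ and $H\nu_Q=0$,
\[\Bigl|\sum_Rp(Q,R)\langle H,L(R)-L(Q)\rangle\Bigr|\leq Cj2^{-j},\]
where the sum is over the children of $Q$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{convergence}]
Let $(E_i,a_i,b_i)$, $i\geq1$, list all triples in which $a_i<b_i$ are rational numbers and $E_i$ is a matrix with one entry equal to $1$ and the others equal to $0$. Write $\ell_i(Q)=\langle E_i,L(Q)\rangle\in[-1,1]$.

For each $i$, the set
\[\mathcal H_i=\Bigl\{\sum_{l=1}^i2^{-l}\theta_lE_l:\theta_1,\ldots,\theta_i\in\{0,1\}\Bigr\}\]
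is finite. Its elements are rational matrices with more columns than rows, so each has a nonzero integer vector in its kernel. (This is the only use of the assumption that the target has dimension less than $n$.) Since $k(j)\to\infty$, we can choose integers $1<t_1<t_2<\cdots$ so that every matrix in $\mathcal H_i$ annihilates a nonzero $\nu\in\Z^n$ with $|\nu|_1\leq k(t_i)$.

Starting at time $t_i$, the gambler buys $\ell_i$ whenever it is below $a_i$ and sells it whenever it is above $b_i$. Formally, for $Q\in\cQ_j$ put $\theta_i(Q)=0$ if $j<t_i$, and if $j\geq t_i$ put
\[\theta_i(Q)=\begin{cases}
1&\text{if }\ell_i(Q)<a_i,\\
0&\text{if }\ell_i(Q)>b_i,\\
\theta_i(\text{parent of }Q)&\text{otherwise.}
\end{cases}\]
The combined stake is
\[H(Q)=\sum_{i\geq1}2^{-i}\theta_i(Q)E_i,\]
and $\|H(Q)\|\leq1$. If $j<t_1$ then $H(Q)=0$, and if $t_i\leq j<t_{i+1}$ then $H(Q)\in\mathcal H_i$. In either case we can choose a nonzero $\nu_Q\in\Z^n$ with
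\[H(Q)\nu_Q=0\quad\text{and}\quad|\nu_Q|_1\leq k(j).\]
This is our steering.

Let $U_i(T)$ be the number of $j<T$ with $\theta_i(Q_j)=1$ and $\theta_i(Q_{j+1})=0$. Then
\begin{equation}\label{upcrossing}
(b_i-a_i)U_i(T)\leq2+\sum_{j<T}\theta_i(Q_j)\bigl(\ell_i(Q_{j+1})-\ell_i(Q_j)\bigr).
\end{equation}
To see this, split the indices $j<T$ with $\theta_i(Q_j)=1$ into maximal runs $\alpha\leq j<\beta$. Such a run contributes $\ell_i(Q_\beta)-\ell_i(Q_\alpha)$ to the sum, and $\ell_i(Q_\alpha)<a_i$. Exactly $U_i(T)$ runs end with $\theta_i(Q_\beta)=0$, and for these $\ell_i(Q_\beta)>b_i$. There is at most one other run, with $\beta=T$, and it contributes at least $-2$.

Multiply \eqref{upcrossing} by $2^{-i}$, sum over $i$ and take expectations. Conditioning on $Q_j$ and applying Lemma \ref{drift}, we obtain
\begin{align*}
\sum_{i\geq1}2^{-i}(b_i-a_i)\,\EE U_i(T)&\leq2+\sum_{j<T}\EE\bigl\langle H(Q_j),L(Q_{j+1})-L(Q_j)\bigr\rangle\\
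&\leq2+C\sum_{j\geq1}j2^{-j}=2+2C.
\end{align*}
By monotone convergence, almost surely $\sup_TU_i(T)<\infty$ for every $i$.

If the bounded sequence $L(Q_j)$ diverges, then one of its entries diverges, so for some $i$,
\[\liminf_{j\to\infty}\ell_i(Q_j)<a_i<b_i<\limsup_{j\to\infty}\ell_i(Q_j).\]
Then $\theta_i(Q_j)$ takes both values infinitely often, and $U_i(T)\to\infty$. Hence divergence has probability zero.
\end{proof}

\section{Estimate of the Drift}\label{estimate}

We first treat the unit cube.

\begin{lemma}\label{oscillation}
Let $\nu\in\Z^n\setminus\{0\}$ and $\lambda>0$. Suppose $V\colon[0,1]^n\to\R^n$ satisfies $\Lip(V)\leq1$, $V(0)=0$ and $\langle V,\nu\rangle=0$ everywhere. Then
\[\Bigl|\int_{[0,1]^n}\cos(\lambda\langle\nu,z\rangle)\dv V(z)\dd z\Bigr|\leq\frac{2n(2\sqrt n+1)}{\lambda}.\]
\end{lemma}

\begin{proof}
Write $c(z)=\cos(\lambda\langle\nu,z\rangle)$. Since $\nabla c$ is parallel to $\nu$, we have $c\dv V=\dv(cV)$ almost everywhere. By the divergence theorem, the integral is a signed sum of the $2n$ integrals of $cV_i$ over the faces $\{z_i=0\}$ and $\{z_i=1\}$, $1\leq i\leq n$.

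Fix $i$. If $\nu$ is a multiple of the $i$th coordinate vector then $V_i=0$. Otherwise $|\nu_l|\geq1$ for some $l\neq i$. Since $|V_i|\leq\sqrt n$ and $\Lip(V_i)\leq1$, integration by parts in $z_l$ gives
\[\Bigl|\int_0^1cV_i\dd z_l\Bigr|\leq\frac{2\sqrt n+1}{\lambda}\]
for all values of the other variables. So the same bound holds for the integral over each face.
\end{proof}

\begin{proof}[Proof of Lemma \ref{drift}]
Let $u=\langle H,f'\rangle$, so that $|u|\leq\sqrt n$ almost everywhere. On each child $R$ of $Q$, let $\overline w$ be the Lebesgue average of $w_Q$ over $R$. By the definitions of $p(Q,R)$ and $L(R)$,
\[\sum_Rp(Q,R)\langle H,L(R)-L(Q)\rangle=\fint_Qu(\overline w-w_Q)\dd x+\fint_Qu(w_Q-1)\dd x.\]
The oscillation of $w_Q$ on a child is at most $\pi2^{j^2}|\nu_Q|_1r_{j+1}\leq\pi j2^{-j}$. So the first term on the right has absolute value at most $\pi\sqrt n\,j2^{-j}$.

For the second term, write $Q=q+r_j[0,1]^n$ and define
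\[V(z)=H^{\mathsf T}\,\frac{f(q+r_jz)-f(q)}{r_j}.\]
Then $\Lip(V)\leq1$, $V(0)=0$ and $\dv V(z)=u(q+r_jz)$ almost everywhere. Also $\langle V,\nu_Q\rangle=0$, because $H\nu_Q=0$. Since $2^{j^2}q\in\Z^n$ and $2^{j^2}r_j=2^j$,
\[\fint_Qu(w_Q-1)\dd x=\frac12\int_{[0,1]^n}\cos\bigl(2\pi2^j\langle\nu_Q,z\rangle\bigr)\dv V(z)\dd z.\]
By Lemma \ref{oscillation}, this has absolute value at most $n(2\sqrt n+1)2^{-j}$.
\end{proof}

With Lemma \ref{drift} established, Proposition \ref{convergence} and Theorem \ref{main} are proved.

\begin{remark}\label{finalremark}
For $Q\in\cQ_j$, \eqref{comparable} gives $\mu(Q)\leq(3/2)^j|Q|$. Hence $\mu(B(x,s))\leq(3/2)^j(4s)^n$ whenever $r_j\leq s\leq r_{j-1}$, and so $\mu(B(x,s))=O(s^{n-\tau})$ uniformly in $x$ for every $\tau>0$. By the mass distribution principle, the points of $N$ at which a given Lipschitz map $\R^n\to\R^{n-1}$ is differentiable form a set of Hausdorff dimension $n$. In particular, our construction does not give the refinement indicated in the closing remark of \cite{PS15}, that for maps into $\R^m$, $m<n$, the null set may have Hausdorff dimension arbitrarily close to $m$.
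\end{remark}

\end{document}
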